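\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Sharp ellipticity thresholds]{Sharp Ellipticity Thresholds for Stochastic Control with Measurable Diffusion}
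\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stochastic control problems in $\R^n$ whose diffusion matrix $a$ is uniformly elliptic but only measurable in the state, and we find how much anisotropy they tolerate. Under the Cordes condition $(\tr a)^2\ge\theta|a|^2$ with $\theta>n-1$, the value function is the unique bounded $L^p$-viscosity solution of the Hamilton-Jacobi-Bellman (HJB) equation and the usual feedback is optimal. Our main result is that, for every $n\ge3$, the constant $n-1$ cannot be lowered: for each $\theta<n-1$, uniqueness fails both for the HJB equation and, in law, for the state equation. Uniqueness also fails with ellipticity ratio $1+C/\sqrt n$, which is the optimal order in $n$. These counterexamples persist under all $L^\infty$-small perturbations of the diffusion matrix. For general fully non-linear equations with measurable ingredients, we show that the critical ellipticity ratio for uniqueness is exactly $4$ in $\R^3$ and exactly $3$ in $\R^4$.
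\end{abstract}

\maketitle
{\bf Mathematics Subject Classification (2020):} 93E20, 49L25, 35D40, 35R05, 60H10

{\bf Keywords:} stochastic optimal control, measurable coefficients, $L^p$-viscosity solution, weak uniqueness, Cordes condition, laminates

\tableofcontents

\section{Introduction}
Consider the problem of minimizing the discounted cost
\begin{equation}\label{eq:J}
J(x,u(\cdot)):=\E\int_0^\infty e^{-\rho t}l(y(t),u(t))\,dt,
\end{equation}
where the state solves
\begin{equation}\label{eq:SDE}
dy(t)=b(y(t),u(t))\,dt+\sigma(y(t),u(t))\,dW(t),\qquad y(0)=x\in\R^n.
\end{equation}
The coefficients are bounded and merely measurable in the state, and $a:=\frac12\sigma\sigma^T$ is uniformly elliptic. The associated Hamilton-Jacobi-Bellman (HJB) equation has the form
\begin{equation}\label{eq:HJB}
\rho v-H(x,Dv,D^2v)=0,\qquad x\in\R^n.
\end{equation}

\paragraph{\textbf{Literature review.}}
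When $\sigma$ is uniformly continuous in $x$, this problem was solved by de Feo \cite{dF} by means of the $L^p$-viscosity theory of \cite{CCKS,Sw}. The value function is then the unique solution of \eqref{eq:HJB}, it has two Sobolev derivatives, and minimizing the Hamiltonian gives an optimal feedback. The continuity of $\sigma$ cannot simply be dropped. Nadirashvili \cite{Nad} (see also Safonov \cite{Saf}) constructed a measurable uniformly elliptic $a$ in dimension $n\ge3$ for which uniqueness fails even in the absence of control. What survives in general is described in \cite{Cr,CPP}: the value function is an extremal solution of an HJB equation that may have others.

There is one classical hypothesis that requires no regularity at all. It is the condition of Cordes \cite{Co},
\begin{equation}\label{eq:cordes}
\inf\theta(a)>n-1,\qquad\text{where}\quad \theta(a):=\frac{(\tr a)^2}{|a|^2},
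\end{equation}
which yields a $W^{2,2}$ theory for linear and Bellman equations \cite{Ta,MPS,SS}. Radial examples show that it is needed for that theory. They do not show that it is needed for the control problem, because they are discontinuous at a single point, and such operators still determine a unique diffusion \cite{CEF}. The following questions therefore remain. Does uniqueness persist beyond \eqref{eq:cordes}? Does it hold for all ellipticity ratios below some absolute constant? Can it be restored by a small perturbation of $a$, for instance by adding noise or by letting the controller act on the volatility?

\paragraph{\textbf{Our results.}}
In Sections \ref{sec:HJB} and \ref{sec:ver} we show that, under \eqref{eq:cordes}, the conclusions of \cite{dF} hold with no continuity of $\sigma$, with $W^{2,2}_{\rm loc}$ in place of $W^{2,p}_{\rm loc}$ (Theorems \ref{th:cordes} and \ref{th:ver}). The main results, in Sections \ref{sec:schemes}--\ref{sec:app}, go in the opposite direction. Let $n\ge3$.
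\begin{enumerate}[(1)]
\item \emph{The Cordes constant is sharp} (Theorem \ref{th:main}(a)). For every $\theta<n-1$ there is a Borel matrix field $a_0$, with finitely many values and $\theta(a_0)>\theta$, for which the state equation has two solutions with different laws and the HJB equation has two bounded $L^p$-viscosity solutions.
\item \emph{The critical ellipticity ratio is $1+\Theta(n^{-1/2})$} (Theorem \ref{th:main}(b)). Let $K_n^*$ be the supremum of those $K$ for which uniqueness holds whenever $I\le a\le KI$. Then, with an absolute constant $C$,
\begin{equation}\label{eq:Kn}
1+\frac{2}{\sqrt n-1}\ \le\ K_n^*\ \le\ 1+\frac{C}{\sqrt n}.
\end{equation}
In particular there is no dimension-free threshold above $1$.
\item \emph{Non-uniqueness is stable.} In (1) and (2) it occurs for every control problem whose diffusion matrices are uniformly close to $a_0$, and under every feedback. So uniqueness in law is not a dense property in $L^\infty$.
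\item \emph{Exact thresholds} (Theorem \ref{th:exact}). Consider all equations $\rho v-F(x,D^2v)=f$ with $F$ measurable in $x$ and of ellipticity ratio $K$. In $\R^3$, uniqueness holds if $K<4$ and fails if $K>4$. In $\R^4$ the threshold is $3$.
\end{enumerate}
We do not decide the borderline cases ($\inf\theta(a)=n-1$, and $K$ equal to the threshold in (4)), and we do not determine the exact value of $K_n^*$.

\paragraph{\textbf{Comparison with the literature.}}
As far as we know, (1)--(4) are new. Section \ref{sec:HJB} adapts the classical contraction argument under the Cordes condition \cite{MPS,SS}; it is included so that both sides of each threshold are proved in the same setting. The idea of producing non-uniqueness from infinitely many scales is due to \cite{Nad}. We organize the scales by laminates, as in \cite{MS,AFS}. Related constructions were recently used to disprove Sobolev estimates for non-divergence equations \cite{LST,DL}. The sharp exponent in the Aleksandrov-Bakelman-Pucci estimate was recently found in \cite{CTW,HW}; that problem concerns the size of solutions and not their uniqueness.

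Our main tool is a reduction of non-uniqueness to a linear amplification property of finite martingales (Proposition \ref{prop:amp}). We verify this property through an extremal function, in the spirit of Burkholder \cite{Bu}.

Notation is collected in Appendix \ref{app:not}, and the results we quote are stated in Appendices \ref{app:visc} and \ref{app:krylov}.

\section{The stochastic optimal control problem}\label{sec:formul}
We fix $n\ge2$, a discount factor $\rho>0$ and an exponent $p\in[n,\infty)$.

\begin{hypothesis}\label{hp:control}
The set $U$ is a compact metric space. The maps $b:\R^n\times U\to\R^n$, $\sigma:\R^n\times U\to S^n$ and $l:\R^n\times U\to\R$ are bounded, Borel in $x$ and continuous in $u$. Moreover, $\sigma\ge\lambda I$ for some $\lambda>0$.
\end{hypothesis}

We use the weak formulation. An \emph{admissible pair} at $x$ consists of a progressively measurable $U$-valued process $u(\cdot)$ and a continuous solution $y(\cdot)$ of \eqref{eq:SDE}, on some filtered probability space carrying a Wiener process $W$. The value function $V(x)$ is the infimum of \eqref{eq:J} over all admissible pairs at $x$. A \emph{feedback} is a Borel map $\pi:\R^n\to U$. Its closed loop equation
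\begin{equation}\label{eq:closed}
dy=b(y,\pi(y))\,dt+\sigma(y,\pi(y))\,dW,\qquad y(0)=x,
\end{equation}
always has a weak solution, by (C2) in Appendix \ref{app:krylov}. The Hamiltonian is
\[
H(x,q,M):=\min_{u\in U}H_{\rm cv}(x,q,M,u),\qquad H_{\rm cv}:=a(x,u):M+b(x,u)\cdot q+l(x,u).
\]
It satisfies the next assumption, with $\A$ the closure of the range of $a$ and $N=\sup|b|$. We will also consider other Hamiltonians that satisfy it.

\begin{hypothesis}\label{hp:structure}
The function $H:\R^n\times\R^n\times S^n\to\R$ is Borel and $H(\cdot,0,0)$ is bounded. There are a compact set $\A$ of positive definite matrices and $N\ge0$ such that
\[
H(x,q,M)-H(x,q',M')\le \mathcal P_\A(M-M')+N|q-q'|,\qquad \mathcal P_\A(M):=\max_{a\in\A}a:M.
\]
\end{hypothesis}

\begin{hypothesis}[Cordes condition]\label{hp:cordes}
$\theta_0:=\min_{a\in\A}\theta(a)>n-1$.
\end{hypothesis}

\begin{remark}\label{rem:ratio}
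Let $\A=\{I\le a\le KI\}$. The eigenvalues of $a\in\A$ satisfy $a_i^2\le(K+1)a_i-K$, so
\[
|a|^2\le(K+1)\tr a-Kn\le\frac{(K+1)^2}{4Kn}(\tr a)^2.
\]
Hence Assumption \ref{hp:cordes} holds if $K<(\sqrt n+1)/(\sqrt n-1)$. For $n=4$ this reads $K<3$. For $n=3$ it holds for all $K<4$. Indeed, $\tr a-\sqrt2|a|$ is concave in the eigenvalues, so it suffices to check eigenvalues in $\{1,K\}$. The only restriction comes from $(1,1,K)$, and it is $(2+K)^2>2(2+K^2)$.
\end{remark}

\section{$L^p$-viscosity solutions under the Cordes condition}\label{sec:HJB}
In this section we prove uniqueness and regularity for \eqref{eq:HJB} under Assumption \ref{hp:cordes}. We begin with a standard lemma that does not use this assumption.

\begin{lemma}\label{lem:comp}
Let Assumption \ref{hp:structure} hold. Let $v$ be a bounded $L^p$-viscosity subsolution of \eqref{eq:HJB}, and let $\varphi\in W^{2,p}_{\rm loc}$ be bounded with $\rho\varphi-H(x,D\varphi,D^2\varphi)\ge0$ a.e. Then $v\le\varphi$. The symmetric statement holds for supersolutions.
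\end{lemma}
\begin{proof}
Let $\varphi_\eps:=\varphi+\eps\langle x\rangle$. Then $H(x,D\varphi_\eps,D^2\varphi_\eps)\le\rho\varphi+C\eps$ a.e. The function $v-\varphi_\eps$ attains its maximum at some $x_0$, and the definition of subsolution gives $\rho(v-\varphi)(x_0)\le C\eps$. Thus $v-\varphi_\eps\le C\eps/\rho$ everywhere, and we let $\eps\to0$.
\end{proof}

Under Assumption \ref{hp:cordes} we set
\[
k^2:=\frac{(n-1)(n-\theta_0)}{\theta_0}<1,\qquad k_1^2:=\frac{n}{n-1}k^2,\qquad \A':=\{I+B:\ \tr B=0,\ |B|\le k_1\}.
\]
For $a\in\A$ we have $|na/\tr a-I|^2=n^2/\theta(a)-n\le k_1^2$, so that $na/\tr a\in\A'$. Since $|(\xi\otimes\xi)^\circ|^2=\frac{n-1}{n}|\xi|^4$,
\begin{equation}\label{eq:traceless}
|B\xi\cdot\xi|\le\sqrt{\tfrac{n-1}{n}}\,|B|\,|\xi|^2\qquad\text{whenever }\tr B=0.
\end{equation}
Hence the matrices in $\A'$ are positive definite. Note that $\mathcal P_{\A'}(M)=\tr M+k_1|M^\circ|$.

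\begin{theorem}[Existence, uniqueness and regularity]\label{th:cordes}
Let Assumptions \ref{hp:structure} and \ref{hp:cordes} hold. Then \eqref{eq:HJB} has exactly one bounded $L^p$-viscosity solution $v$. It belongs to $W^{2,2}_{\rm loc}(\R^n)$ and satisfies \eqref{eq:HJB} a.e.
\end{theorem}
\begin{proof}
A bounded solution $v$ exists by (B1).

\emph{Step 1: normalization.} Define $G(x,r,q,M):=nt$, where $t$ is the unique real number with $H(x,q,M-tI)=\rho r$. The functions $G$ and $H-\rho r$ have the same sign and comparable size, and $r\mapsto G$ has difference quotients in a fixed interval $[-c_2,-c_1]\subset(-\infty,0)$. If $t,t'$ correspond to $(x,r,q,M)$ and $(x,r,q',M')$, Assumption \ref{hp:structure} gives $a\in\A$ with $(t-t')\tr a\le a:(M-M')+N|q-q'|$. Therefore, for a constant $N'$,
\begin{equation}\label{eq:G}
G(x,r,q,M)-G(x,r,q',M')\le\mathcal P_{\A'}(M-M')+N'|q-q'|.
\end{equation}
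For $\mu\ge c_2$ and bounded continuous $h$, put $H_h(x,q,M):=G(x,h(x),q,M)+\mu h(x)$. A subsolution (supersolution) $h$ of \eqref{eq:HJB} is a subsolution (supersolution) of $\mu z=H_h(x,Dz,D^2z)$. Moreover,
\begin{equation}\label{eq:Hh}
H_h-H_{h'}\le(\mu-c_1)\sup(h-h')^+.
\end{equation}

\emph{Step 2: a Sobolev solution.} Let $\phi:=e^{-\langle x\rangle}$, $\|f\|_*:=\|\phi f\|_{L^2}$ and $Y:=\{z:\phi z\in W^{2,2}(\R^n)\}$. By Plancherel's theorem, in $L^2(\R^n)$,
\[
k_1\|(D^2z)^\circ\|\le k\|(\mu-\Delta)z\|,\qquad \sqrt\mu\,\|Dz\|+\mu\|z\|\le2\|(\mu-\Delta)z\|.
\]
Conjugation by $\phi$ adds only terms of order at most one, with bounded coefficients. So we can fix $\mu$ so large that $\mu-\Delta:Y\to\phi^{-1}L^2$ is an isomorphism and, for some $\kappa<1$,
\begin{equation}\label{eq:kappa}
k_1\|(D^2z)^\circ\|_*+N'\|Dz\|_*\le\kappa\|(\mu-\Delta)z\|_*,\qquad z\in Y.
\end{equation}
By \eqref{eq:G} and \eqref{eq:kappa}, the map $f\mapsto H_v(x,Dz,D^2z)-\Delta z$, where $z=(\mu-\Delta)^{-1}f$, is a contraction of $\phi^{-1}L^2$. Its fixed point gives $z\in Y$ with $\mu z=H_v(x,Dz,D^2z)$ a.e.

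\emph{Step 3: comparison.} Take $z_j\in C_c^\infty$ with $z_j\to z$ in $Y$. Each $r_j:=\mu z_j-H_v(x,Dz_j,D^2z_j)$ is bounded, and $\|r_j\|_*\to0$. By (B3) there is a bounded $w_j\in W^{2,p}_{\rm loc}\cap Y$ with
\[
\mu w_j-\mathcal P_{\A'}(D^2w_j)-N'|Dw_j|=|r_j|.
\]
By \eqref{eq:kappa}, $w_j\to0$ in $Y$.

Let $h$ be any bounded solution of \eqref{eq:HJB} and let $\beta:=1-c_1/\mu\in[0,1)$. By \eqref{eq:G} and \eqref{eq:Hh}, the function $z_j+w_j+\beta\sup(h-v)^+$ is an a.e.\ supersolution of $\mu z=H_h(x,Dz,D^2z)$. Similarly, $z_j-w_j-\beta\sup(v-h)^+$ is an a.e.\ subsolution. Applying Lemma \ref{lem:comp} and letting $j\to\infty$, we get
\[
|h-z|\le\beta\sup|h-v|\quad\text{a.e.}
\]
The choice $h=v$ gives $v=z$. Thus $v\in W^{2,2}_{\rm loc}$ and $G(x,v,Dv,D^2v)=0$ a.e., which is \eqref{eq:HJB}. For general $h$ we obtain $\sup|h-v|\le\beta\sup|h-v|$, so $h=v$.
\end{proof}

\section{Verification theorem and optimal feedback controls}\label{sec:ver}
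For $n\ge3$, Dynkin's formula for $W^{2,n}_{\rm loc}$-functions does not cover the solution of Theorem \ref{th:cordes}. The next estimate replaces it. It\^o processes are understood as in Appendix \ref{app:krylov}.

\begin{lemma}\label{lem:occ}
Let Assumption \ref{hp:cordes} hold and let $y$ be an It\^o process of class $(\A,N)$. Let $\Omega_0\in\mathcal F_0$ be such that the measure $\nu:=\PP(\Omega_0\cap\{y(0)\in\cdot\})$ has a bounded density. Then there is $C$ such that, for all Borel $f$,
\[
\E\,1_{\Omega_0}\int_0^\infty e^{-\rho t}|f(y(t))|\,dt\le C\|f\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Define the finite measure $m(f):=\E\,1_{\Omega_0}\int_0^\infty e^{-\rho t}\frac{\tr a_t}{n}f(y(t))\,dt$. It\^o's formula for $e^{-i\xi\cdot y}$ gives
\[
|\xi|^2\widehat m=\widehat\nu-\widehat{Bm}\,\xi\cdot\xi-i\xi\cdot\widehat{\beta m}-\widehat{cm}.
\]
Here $B,\beta,c$ are bounded Borel functions. They are the conditional means, given the position, of $na_t/\tr a_t-I$, $nb_t/\tr a_t$ and $n\rho/\tr a_t$. In particular $\tr B=0$ and $|B|\le k_1$.

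Let a subscript $\eps$ denote convolution with a Gaussian kernel. Then $m_\eps\in L^2$ and $|(Bm)_\eps|\le k_1m_\eps$ pointwise, and similar bounds hold for $\beta m$ and $cm$. For $|\xi|>R\ge1$ we use the identity above with \eqref{eq:traceless}. For $|\xi|\le R$ we use that $\widehat m$ is bounded. Plancherel's theorem gives
\[
\|m_\eps\|_{L^2}\le(k+C/R)\|m_\eps\|_{L^2}+\|\nu\|_{L^2}+CR^{n/2}.
\]
Taking $R$ large and then $\eps\to0$, we obtain $m\in L^2$.
\end{proof}

\begin{theorem}[Verification and optimal feedback controls]\label{th:ver}
Let Assumptions \ref{hp:control} and \ref{hp:cordes} hold, and let $v$ be given by Theorem \ref{th:cordes}. Then the following statements hold:
\begin{enumerate}[(i)]
\item $v=V$. An admissible pair is optimal if and only if $u(t)$ minimizes $H_{\rm cv}(y(t),Dv(y(t)),D^2v(y(t)),\cdot)$, a.s., for a.e.\ $t$.
\item For every feedback and every $x$, the solution of \eqref{eq:closed} is unique in law.
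\item There is a feedback which is optimal at every $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix an admissible pair at $x$. Let $d(t)\ge0$ be the value of $H_{\rm cv}-H$ at $(y(t),Dv(y(t)),D^2v(y(t)),u(t))$. By (C1), for a.e.\ $s>0$ the variable $y(s)$ has a density $g_s$. Fix such an $s$, and set
\[
\Omega_0:=\{g_s(y(s))\le j\},\qquad \tau_R:=\inf\{t\ge s:|y(t)|\ge R\}.
\]
Apply It\^o's formula on $[s,\tau_R]$ to mollifications of $v$. Lemma \ref{lem:occ}, for the process started at time $s$, allows us to pass to the limit. Since $v$ satisfies \eqref{eq:HJB} a.e., we get
\[
\E\,1_{\Omega_0}e^{-\rho s}v(y(s))=\E\,1_{\Omega_0}\Big[e^{-\rho\tau_R}v(y(\tau_R))+\int_s^{\tau_R}e^{-\rho t}\big(l(y(t),u(t))-d(t)\big)dt\Big].
\]
Let $R\to\infty$, $j\to\infty$ and $s\to0$, using monotone convergence for $d$ and dominated convergence for the other terms. This yields
\begin{equation}\label{eq:fund}
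v(x)=J(x,u(\cdot))-\E\int_0^\infty e^{-\rho t}d(t)\,dt.
\end{equation}
Since $H_{\rm cv}$ is continuous in $u$ and $U$ is compact, there is a Borel minimizer $\pi(x)$ of $H_{\rm cv}(x,Dv(x),D^2v(x),\cdot)$. Any solution of \eqref{eq:closed} for this $\pi$ has $d=0$. Together with \eqref{eq:fund}, this proves (i) and (iii).

For (ii), apply \eqref{eq:fund} to the uncontrolled problem with the coefficients of \eqref{eq:closed}, with arbitrary $\rho>0$ and $l\in C_b(\R^n)$. All solutions starting at the same point then have the same one-dimensional distributions. Uniqueness in law follows by \cite[Section 6.2]{SV}.
\end{proof}

\section{Non-uniqueness from martingales of matrices}\label{sec:schemes}
In this section we reduce the construction of counterexamples to the construction of a pair of matrix-valued martingales. They will be the Hessians of a subsolution and of a supersolution.

\begin{definition}\label{def:scheme}
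A \emph{splitting scheme} consists of a filtration $(\mathcal F_t)_{t\in\mathbb N}$ of finite $\sigma$-algebras with $\mathcal F_0$ trivial, an a.s.\ finite stopping time $\tau$, and two $S^n$-valued martingales $M_t^+,M_t^-$ stopped at $\tau$, such that:
\begin{enumerate}[(S1)]
\item both $M_{t+1}^+-M_t^+$ and $M_{t+1}^--M_t^-$ are multiples of $\xi_t\otimes\xi_t$, where $\xi_t$ is an $\mathcal F_t$-measurable unit vector;
\item $M_0^--M_0^+$ is positive definite;
\item there is a compact set $\A_1$ of positive definite matrices such that, for infinitely many $t$, on $\{\tau>t\}$ there exist $a^\pm\in\A_1$ with $a^\pm:M_t^\pm=0$.
\end{enumerate}
A \emph{node} of generation $t$ is an atom $\omega$ of $\mathcal F_t$, of positive probability, on which $\tau\ge t$. It is a \emph{leaf} if $\tau=t$ on it. We write $M^\pm(\omega)$ for the value of $M_t^\pm$ on $\omega$.
\end{definition}

\begin{remark}\label{rem:S3}
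If $M\ne0$ and $|\tr M|\le|M|/2$, then $a:=I-(\tr M)M/|M|^2$ satisfies $a:M=0$ and $|a-I|\le1/2$. This is how we will check (S3).
\end{remark}

The next lemma is the usual realization of laminates by oscillating functions.

\begin{lemma}\label{lem:real}
Fix a splitting scheme and $R,\eps>0$. There are open sets $O_\omega\subset B_R$, indexed by the nodes, and functions $\chi_t^\pm\in C_c^\infty(B_R)$ with $\|\chi_t^\pm\|_{C^1}\le\eps$, such that $\Theta_t^\pm:=M_0^\pm+D^2\chi_t^\pm$ satisfy the following.
\begin{enumerate}[(i)]
\item The sets of the children of a node $\omega$ are disjoint subsets of $O_\omega$. Moreover, $|O_\omega|\le2\PP(\omega)|B_R|$ for every node.
\item $\Theta_t^\pm=M^\pm(\omega)$ on $O_\omega$, if $\omega$ is a node of generation $t$ or a leaf of an earlier generation.
\item $\|\Theta_t^\pm\|_{L^n(L_t)}\le\eps$, where $L_t$ is the complement in $B_R$ of the sets in (ii).
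\end{enumerate}
\end{lemma}
\begin{proof}
Start with the set $B_R$ and $\chi_0^\pm=0$. Let $\omega$ be a node of generation $t$ that is not a leaf. Its children $\omega'$ have conditional probabilities $\PP(\omega'|\omega)$ and increments $s^\pm_{\omega'}\,\xi\otimes\xi$. Divide $[0,1]$ into intervals of lengths $\PP(\omega'|\omega)$, and consider the two $1$-periodic step functions equal to $s_{\omega'}^\pm$ on these intervals. They have mean zero. After mollification at a small scale, they are therefore the second derivatives of smooth periodic functions $h^\pm$.

Choose $\zeta\in C_c^\infty(O_\omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on an open subset $O'$ of almost full measure. Add to $\chi_t^\pm$ the function
\[
j^{-2}\zeta(x)\,h^\pm(j\,\xi\cdot x).
\]
As $j\to\infty$, its $C^1$ norm tends to $0$ and its Hessian is eventually bounded by $1+\max|s^\pm_{\omega'}|$. Let $O_{\omega'}$ be the open set of those $x\in O'$ for which $j\,\xi\cdot x$ lies, modulo $1$, in the interval of $\omega'$ and outside the mollified zones. The added Hessian equals $s_{\omega'}^\pm\,\xi\otimes\xi$ on $O_{\omega'}$.

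By equidistribution, $|O_{\omega'}|/|O_\omega|$ is as close to $\PP(\omega'|\omega)$ as we wish. The remaining part of $O_\omega$ thus has arbitrarily small measure. The Hessians on it are bounded independently of these choices, and they are never modified again. Doing this for the finitely many nodes of each generation, with summable errors, proves the lemma.
\end{proof}

\begin{prop}\label{prop:nonuniq}
Fix a splitting scheme, a compact set $\A$ of positive definite matrices, and $N\ge0$. There are $\psi\in C_c^\infty(\R^n)$ and disjoint open sets $O_\omega$, indexed by the leaves, with the following property. Let $F$ satisfy Assumption \ref{hp:structure} with $\A,N$, let $F(\cdot,0,0)=0$, and suppose that
\begin{equation}\label{eq:leaf}
F(x,0,M^+(\omega))\ \ge\ 0\ \ge\ F(x,0,M^-(\omega))\qquad\text{for every leaf $\omega$ and }x\in O_\omega.
\end{equation}
Set $H(x,q,M):=F(x,q-D\psi(x),M)+\rho\psi(x)$. Then the following statements hold:
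\begin{enumerate}[(i)]
\item Equation \eqref{eq:HJB} has two distinct bounded $L^p$-viscosity solutions.
\item If $F=a(x):M+b(x)\cdot q$, then $dy=b(y)dt+\sqrt{2a(y)}\,dW$, $y(0)=0$, has two weak solutions with different values of $\E\int_0^\infty e^{-\rho s}H(y(s),0,0)\,ds$.
\end{enumerate}
\end{prop}
\begin{proof}
Enlarging $\A$, we may assume $\A_1\subset\A$. Write $M_0^\pm=M^0\mp\Gamma$. By (S2), $c_0:=\min_{a\in\A}a:\Gamma>0$. Fix $\zeta\in C_c^\infty(\R^n)$ with $\zeta=1$ on $B_1$, and let
\[
\psi(x):=\tfrac12\zeta(x/R)\,M^0x\cdot x.
\]
Then $D^2\psi$ is bounded independently of $R$. Apply Lemma \ref{lem:real}, with $R$ and $\eps$ to be chosen. Below, $C$ and $C'$ do not depend on $R$, $\eps$, $t$ or $F$.

\emph{Step 1: approximating equations.} Let $t$ range over the times in (S3). Let $E_t$ be the union of the sets $O_\omega$ over the nodes of generation $t$ that are not leaves. Then $|E_t|\le2\PP(\tau>t)|B_R|\to0$. Outside $E_t$ put $F_t^\pm:=F$. On each $O_\omega\subset E_t$ put $F_t^\pm:=a^\pm:M$, with $a^\pm$ from (S3). Define $H_t^\pm$ from $F_t^\pm$ as $H$ was defined from $F$.

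Let $\varphi_t^\pm:=\psi+\chi_t^\pm$. On $B_R$ we have $D^2\varphi_t^\pm=\Theta_t^\pm\pm\Gamma$, so Assumption \ref{hp:structure} gives
\[
\pm F_t^\pm(x,0,D^2\varphi_t^\pm)\ge c_0\pm F_t^\pm(x,0,\Theta_t^\pm).
\]
The last term, with its sign, is non-negative on $B_R\setminus L_t$ by \eqref{eq:leaf} and (S3). On $L_t$ it is at least $-C|\Theta_t^\pm|$. Outside $B_R$ we have $\varphi_t^\pm=\psi$. Since $\|\chi_t^\pm\|_{C^1}\le\eps$, it follows that on all of $\R^n$
\begin{equation}\label{eq:strict}
\pm\big(H_t^\pm(x,D\varphi_t^\pm,D^2\varphi_t^\pm)-\rho\varphi_t^\pm\big)\ge c_0-g_t,
\end{equation}
where
\[
g_t:=C\big(\eps+1_{\{|x|\ge R\}}+(|\Theta_t^+|+|\Theta_t^-|)1_{L_t}\big).
\]
By (C1), Lemma \ref{lem:real}(iii) and Chebyshev's inequality, every It\^o process of class $(\A,N)$ starting at $0$ satisfies $\E\int_0^\infty e^{-\rho s}g_t(y(s))ds\le C'(\eps+R^{-2})$. We now fix $R$ and $\eps$ so that
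\begin{equation}\label{eq:small}
\eps+C'(\eps+R^{-2})\le \frac{c_0}{2\rho}.
\end{equation}
Note that $|\varphi_t^\pm(0)|\le\eps$.

\emph{Step 2: proof of (i).} Let $w_t$ be given by (B3) with right-hand side $g_t$ and discount $\rho$, so that $w_t(0)\le C'(\eps+R^{-2})$. By \eqref{eq:strict}, $\varphi_t^++c_0/\rho-w_t$ is an a.e.\ subsolution for $H_t^+$, and $\varphi_t^--c_0/\rho+w_t$ is an a.e.\ supersolution for $H_t^-$. Let $v_t^\pm$ be solutions for $H_t^\pm$ given by (B1); they are bounded uniformly in $t$. Lemma \ref{lem:comp} and \eqref{eq:small} give $\pm v_t^\pm(0)\ge c_0/(2\rho)$. By (B2), along a subsequence $v_t^\pm$ converge to solutions $v^\pm$ for $H$. These satisfy $v^+(0)>0>v^-(0)$.

\emph{Step 3: proof of (ii).} Now $F_t^\pm$ are linear. Let $y_t^\pm(\cdot)$ be weak solutions of the corresponding equations, starting at $0$. It\^o's formula for $\varphi_t^\pm$, together with \eqref{eq:strict} and \eqref{eq:small}, gives
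\[
\pm\E\int_0^\infty e^{-\rho s}H_t^\pm(y_t^\pm(s),0,0)\,ds\ge\frac{c_0}{2\rho}.
\]
By (C3), along a subsequence these processes converge in law to weak solutions of the equation with coefficients $a,b$, and the two inequalities pass to the limit.
\end{proof}

\section{Sharpness of the Cordes condition}\label{sec:sharp}
In this section we construct splitting schemes for linear operators and prove the main theorem. We identify diagonal matrices with vectors. We write $\|\cdot\|$ for the $\ell^1$ norm, $\one:=(1,\dots,1)$ and $\Sigma:=\{X\in\R^n:\one\cdot X=0\}$. Throughout, $\OO\subset(0,\infty)^n$ is an open cone containing $\one$.

\subsection{Amplification}
\begin{definition}
A \emph{tree} from $A\in\OO$ is an $\OO$-valued martingale $A_0=A,A_1,\dots,A_T$ on a finite filtered probability space, together with adapted \emph{directions} $i_t\in\{1,\dots,n\}$, such that $A_{t+1,i_t}=A_{t,i_t}$. Given $X\in\Sigma$, we define $X_t\in\Sigma$ by $X_0=X$ and
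\[
X_{t+1,j}=\frac{A_{t+1,j}}{A_{t,j}}X_{t,j}\quad(j\ne i_t).
\]
Let $\G$ be the event that $A_T$ is a multiple of $\one$. We set
\[
\nu(X):=\E\big[\|X_T\|1_\G\big],\qquad \B(A,X):=\sup\{\nu(X):\text{trees from }A\}\in[0,\infty].
\]
The cone $\OO$ is \emph{amplifying} if $\B(\one,X)=\infty$ for all $X\in\Sigma\setminus\{0\}$.
\end{definition}

Equivalently, the componentwise quotient $\overline M_t:=X_t/A_t$ changes only in the coordinate $i_t$, and it does so in such a way that $A_t\cdot\overline M_t=0$. One may think of $\overline M$ as the Hessian of a solution, and of $A$ as the coefficient multiplied by an invariant density. Then $\nu$ measures the first-order effect of perturbing the coefficient on $\G$.

On each outcome the map $X\mapsto X_T$ is a linear bijection of $\Sigma$, and $\nu$ is a seminorm. Hence $\B(A,\cdot)$ is lower semicontinuous and absolutely homogeneous. Also, $\B$ is unchanged when $A$ is multiplied by a positive number, and $\B(\one,X)\ge\|X\|$. Trees can be concatenated, so for every tree from $A$
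\begin{equation}\label{eq:bellman}
\B(A,X)\ge\E\,\B(A_T,X_T).
\end{equation}

\begin{prop}\label{prop:amp}
Let $\OO$ be amplifying. There are a splitting scheme of diagonal matrices, a finite set $\mathcal V\subset\OO$ and $\gamma_0>0$ such that, for every leaf $\omega$, some $A(\omega)\in\mathcal V$ satisfies
\begin{equation}\label{eq:robust}
\pm A(\omega)\cdot M^\pm(\omega)\ge\gamma_0|M^\pm(\omega)|.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: one tree for all $X$.} Let $\mathcal L$ be the set of linear functionals $\ell$ on $\Sigma$ such that $|\ell|\le\nu$ for some tree from $\one$. A random choice between two trees averages their seminorms, so $\mathcal L$ is convex. By the Hahn-Banach theorem, $\sup_{\ell\in\mathcal L}\ell(X)=\B(\one,X)=\infty$ for all $X\neq0$. A convex set contained in no half-space is the whole space. So for each $j$ there is a tree with $\nu(X)\ge4n|X_j|$. Choosing $j$ uniformly at random, we obtain a tree from $\one$ with
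\begin{equation}\label{eq:four}
\nu(X)\ge4\|X\|\qquad\text{for all }X\in\Sigma.
\end{equation}
We fix this tree. We have $\PP(\G)<1$. Otherwise every $A_t$ would be a multiple of $\one$, hence constant since each step fixes a coordinate, and this contradicts \eqref{eq:four}.

\emph{Step 2: carrying a small trace.} For $\delta>0$ let
\[
\mathcal Z:=\{M\in\R^n:\ M^\circ\ne0,\ |\one\cdot M|\le\delta\|M^\circ\|\}.
\]
We claim that, if $\delta$ is small, there is $\gamma_0>0$ with the following property. Every $M\in\mathcal Z$ is the initial value of a martingale $M_t$ on the tree, with $M_{t+1}-M_t\in\R e_{i_t}$, such that
\begin{equation}\label{eq:claim}
M_T\in\mathcal Z\ \text{ on }\G,\qquad A_T\cdot M_T\ge\gamma_0|M_T|\ \text{ on }\G^c.
\end{equation}

By homogeneity assume $\|M^\circ\|=1$. Let $X_0:=M^\circ$ and $\overline M_t:=X_t/A_t$. Define
\[
D:=\delta\,1_{\G^c}+\lambda\|X_T\|1_\G,\qquad \lambda:=\frac{\one\cdot M-\delta\,\PP(\G^c)}{\nu(M^\circ)},\qquad D_t:=\E[D|\mathcal F_t].
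\]
Then $D_0=\one\cdot M$, and $|\lambda|\le\delta/2$ by \eqref{eq:four}. Let $M_0:=M$. Obtain $M_{t+1}$ from $M_t$ by changing only the coordinate $i=i_t$, so that $A_{t+1}\cdot M_{t+1}=D_{t+1}$. Since $A_{t+1,i}=A_{t,i}$,
\[
A_{t,i}\,\E[M_{t+1,i}|\mathcal F_t]=D_t-\sum_{j\ne i}A_{t,j}M_{t,j}=A_{t,i}M_{t,i}.
\]
So $M_t$ is a martingale. The construction is linear in $(M,D)$, and the data $(M^\circ,0)$ produce $\overline M_t$. Hence, with constants $c,C>0$ depending only on the tree,
\[
\|M_T-\overline M_T\|\le C\delta,\qquad c\le\|\overline M_T\|\le C.
\]
On $\G$ we have $A_T=m\one$ and $\overline M_T=X_T/m\in\Sigma$. For small $\delta$ it follows that
\[
|\one\cdot M_T|=\frac{|D|}{m}=|\lambda|\,\|\overline M_T\|\le\frac\delta2\|\overline M_T\|\le\delta\|M_T^\circ\|,
\]
and $M_T^\circ\neq0$. On $\G^c$ we have $A_T\cdot M_T=\delta$ and $|M_T|\le2C$. This proves \eqref{eq:claim}. We also take $\delta\le1/(2\sqrt n)$, so that Remark \ref{rem:S3} applies to all of $\mathcal Z$.

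\emph{Step 3: iteration.} Let $M_0^\pm:=e_1-e_2\mp(\delta/n)\one\in\mathcal Z$. Run independent copies of the tree one after the other, and let $\tau$ be the end of the first copy in which $\G$ fails. Along each copy, move both $M^+$ and $-M^-$ by Step 2; this is possible because $\mathcal Z=-\mathcal Z$. The time $\tau$ is a.s.\ finite, (S1) and (S2) are clear, and (S3) holds at the multiples of $T$. Let $\mathcal V$ be the set of values of $A_T$, and let $A(\omega)$ be the value taken in the last copy. Then \eqref{eq:robust} follows from \eqref{eq:claim}.
\end{proof}

\subsection{Two amplifying cones}
In the first cone, one coefficient is free and all the others are almost equal.

\begin{prop}\label{prop:cone1}
Let $n\ge3$ and $0<\eta<1/2$. The cone
\[
\OO:=\{A\in(0,\infty)^n:\ A_j<(1+2\eta)A_i\ \text{ for all }i,j\ge2\}
\]
is amplifying.
\end{prop}
\begin{proof}
Let $g:=\B(\one,e_1-e_2)>0$. Each of the four steps below applies \eqref{eq:bellman} to a tree of length one. In this proof $A_j$ denotes the $j$-th coordinate of $A$, and $(A',X')$ is the outcome. We take $\eps\in(0,1)$.

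\emph{Step 1: if $A_1\ge A_2=\dots=A_n$, then $\B(A,X)\ge\B(\one,X)$.} Use direction $1$ and multiply $A_2,\dots,A_n$ by a common positive random factor of mean one. Let this factor equal $s:=A_1/A_2$ with probability $(1-\eps)/s$. On that event $A'=A_1\one$ and $X'=sX$. Hence $\B(A,X)\ge(1-\eps)\B(\one,X)$, and $\eps$ is arbitrary.

\emph{Step 2: $\B(A,X)\ge g|X_1|$ for every $A\in\OO$.} Use direction $2$. With a small probability $\alpha$, move to
\[
A'=\big((1-\eps)A_1/\alpha,\,A_2,\dots,A_2\big).
\]
Otherwise move to the vector determined by the martingale property. That vector has first coordinate $\eps A_1/(1-\alpha)$, and its other coordinates tend to those of $A$ as $\alpha\to0$. So it lies in $\OO$ for small $\alpha$. Keeping only the first outcome and using Step 1, we get $\B(A,X)\ge\B(\one,\alpha X')$. As $\alpha\to0$ we have $\alpha X'\to(1-\eps)X_1(e_1-e_2)$. The claim follows by lower semicontinuity.

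\emph{Step 3: if $A_2=\dots=A_n$, then $\B(A,X)\ge g\eta|X_j|$ for every $j\ge2$.} Use direction $1$ and multiply only $A_j$ by $1\pm\eta$, with equal probabilities. Both outcomes lie in $\OO$, and $X_1'=X_1\mp\eta X_j$. By Step 2, $\B(A,X)\ge g\,\E|X_1'|\ge g\eta|X_j|$.

\emph{Step 4: $g=\infty$.} Start from $(\one,e_1-e_2)$ and use direction $3$. Multiply only $A_1$ by $2-\eta/2$ or by $\eta/2$, with equal probabilities. In the first case $X_1'=2-\eta/2$, and we apply Step 2. In the second case $X_2'=-1$, and we apply Step 3. We obtain
\[
g\ge\tfrac12(2-\eta/2)\,g+\tfrac12\eta\,g=(1+\eta/4)\,g.
\]
Hence $g=\infty$. By Steps 2 and 3, $\B(\one,X)=\infty$ for every $X\ne0$.
\end{proof}

In the second cone all coefficients are almost equal. Here the gain from $n/2$ directions adds up linearly, while the coefficients only perform a random walk.

\begin{prop}\label{prop:cone2}
There is an absolute constant $C$ such that, for every $n\ge3$, the cone
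\[
\OO:=\big\{A\in(0,\infty)^n:\ \max_jA_j<(1+C/\sqrt n)\min_jA_j\big\}
\]
is amplifying.
\end{prop}
\begin{proof}
For each fixed $n$, Proposition \ref{prop:cone1} gives a single tree satisfying \eqref{eq:four}, and this tree takes finitely many values. So, by enlarging $C$, it suffices to treat large $n$, provided we check that a bound $\nu\ge2\|\cdot\|$ implies amplification. To check this, suppose that for every $X\in\Sigma$ there is a tree from $\one$ with $\nu(X)\ge2\|X\|$. By \eqref{eq:bellman} and induction, $\B(\one,X)\ge2^j\|X\|$ for all $j$, so $\OO$ is amplifying.

Let $n$ be large and set
\[
h:=\lfloor n/2\rfloor,\qquad L:=\lceil\sqrt{2h}\,\rceil,\qquad \eta:=16/(h-1).
\]
Then $2\eta L=O(n^{-1/2})$. So for a suitable $C$, every vector with entries in $[1-2\eta L,1+2\eta L]$ lies in $\OO$.

Fix $X\in\Sigma$. Let $J$ be a set of $h$ indices at which $|X_j|$ is smallest. Put $s_j:=0$ for $j\in J$ and $s_j:=\operatorname{sign}X_j$ for $j\notin J$. Then
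\begin{equation}\label{eq:sX}
s\cdot X\ge\tfrac12\|X\|,\qquad s\cdot X\ge\sum_{j\in J}|X_j|.
\end{equation}
Let $S_t$ be a simple random walk from $0$, stopped when $|S_t|=L$. Define
\[
A_t:=\one+\eta S_t\,s,\qquad t=0,\dots,h,
\]
and use each index of $J$ once as a direction. This is a tree, since $s$ vanishes on $J$. Add a last step, in a direction $i\in J$, which moves to $\one$ or to $2A_h-\one$ with equal probabilities. By Kolmogorov's inequality the walk is stopped with probability at most $h/L^2\le1/2$. So the event $\G'$ that it is not stopped and $A_T=\one$ has probability at least $1/4$.

The coordinates of $\overline M_t=X_t/A_t$ outside $J$ never change. Since $A_t\cdot\overline M_t=0$, a step of the walk in direction $j\in J$ changes the $j$-th coordinate of $\overline M$ by $\mp\eta\,s\cdot X$. On $\G'$ we have $X_T=\overline M_T$. By \eqref{eq:sX}, on this event
\[
\|X_T\|\ge s\cdot X+\sum_{j\in J\setminus\{i\}}\big(\eta\,s\cdot X-|X_j|\big)\ge(h-1)\eta\,s\cdot X\ge8\|X\|.
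\]
Therefore $\nu(X)\ge2\|X\|$.
\end{proof}

\subsection{Stable non-uniqueness}
\begin{theorem}[Sharpness and stability]\label{th:main}
Let $n\ge3$, $N\ge0$ and $\theta<n-1$, and let $C$ be the constant of Proposition \ref{prop:cone2}. For each of the two conditions
\begin{enumerate}[(a)]
\item $\theta(a_0(x))>\theta$ for all $x$,
\item $I\le a_0(x)<(1+C/\sqrt n)I$ for all $x$,
\end{enumerate}
there is a Borel map $a_0:\R^n\to S^n$ which satisfies it and whose range is a finite set of positive definite diagonal matrices. Moreover, there are $\gamma>0$ and $\psi\in C_c^\infty(\R^n)$ with the following property. Let $U,b,\sigma$ be as in Assumption \ref{hp:control}, with
\[
|b(x,u)|\le N,\qquad |a(x,u)-a_0(x)|\le\gamma\qquad\text{for all }x,u,
\]
and let $l(x,u):=\rho\psi(x)-b(x,u)\cdot D\psi(x)$. Then the following statements hold:
\begin{enumerate}[(i)]
\item The HJB equation has at least two bounded $L^p$-viscosity solutions, and it has no bounded solution in $W^{2,n}_{\rm loc}$.
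\item For every feedback, the closed loop equation starting at $0$ has two weak solutions with different costs. In particular, uniqueness in law fails.
\end{enumerate}
\end{theorem}
\begin{proof}
In case (b), apply Proposition \ref{prop:amp} to the cone of Proposition \ref{prop:cone2}. Divide each element of $\mathcal V$ by its smallest coordinate. Then \eqref{eq:robust} still holds, with another $\gamma_0>0$.

In case (a), apply it to the cone of Proposition \ref{prop:cone1}, with $\eta$ such that $(n-1)/(1+2\eta)^2>\theta$. Multiply the first coordinate of every element of $\mathcal V$ by a small $s>0$, and divide the first coordinate of $M_t^\pm$ by $s$. This preserves (S1)--(S3), with another $\A_1$, and it preserves \eqref{eq:robust}, with another $\gamma_0$. As $s\to0$, for each $A\in\mathcal V$,
\[
\theta(\diag A)\to\frac{(A_2+\dots+A_n)^2}{A_2^2+\dots+A_n^2}\ge\frac{n-1}{(1+2\eta)^2}>\theta.
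\]
Since $\mathcal V$ is finite, we can fix $s$ so that $\theta(\diag A)>\theta$ for all $A\in\mathcal V$.

In both cases, choose $\gamma\in(0,\gamma_0]$ so small that
\[
\A:=\{a\in S^n:\ |a-\diag A|\le\gamma\text{ for some }A\in\mathcal V\}
\]
consists of positive definite matrices. Let $\psi$ and $O_\omega$ be given by Proposition \ref{prop:nonuniq}. Define $a_0:=\diag A(\omega)$ on $O_\omega$ for each leaf $\omega$. Elsewhere let $a_0:=\diag A$ for one fixed $A\in\mathcal V$. By \eqref{eq:robust},
\[
\pm\,a(x,u):M^\pm(\omega)\ge(\gamma_0-\gamma)|M^\pm(\omega)|\ge0\qquad\text{for }x\in O_\omega,\ u\in U.
\]
Hence $F(x,q,M):=\min_{u}\{a(x,u):M+b(x,u)\cdot q\}$ satisfies \eqref{eq:leaf}. The function $H$ of Proposition \ref{prop:nonuniq} is then the Hamiltonian of the control problem with cost $l$, so there are two solutions. This also applies with $p=n$. By Lemma \ref{lem:comp}, a bounded solution in $W^{2,n}_{\rm loc}$ would coincide with both, so none exists. This proves (i).

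For (ii), apply Proposition \ref{prop:nonuniq}(ii) to the coefficients $a(x,\pi(x))$ and $b(x,\pi(x))$.
\end{proof}

\begin{remark}
The upper bound in \eqref{eq:Kn} is Theorem \ref{th:main}(b). The lower bound follows from Theorems \ref{th:cordes} and \ref{th:ver} and Remark \ref{rem:ratio}. Taking $U$ to be a point and $b=0$, we see that uniqueness in law fails on a whole ball of $L^\infty(\R^n;S^n)$. This ball contains $a_0+\eps I$ for all small $\eps$, so a small independent noise does not restore uniqueness.
\end{remark}

\section{Application to fully non-linear equations in dimensions three and four}\label{sec:app}
In this section we consider the general equations of the theory in \cite{CCKS}, for which Proposition \ref{prop:nonuniq} gives exact thresholds. Let $\M^+$ and $\M^-$ be the maximum and the minimum of $a:M$ over $I\le a\le KI$. We say that a Borel function $F:\R^n\times S^n\to\R$ has \emph{ellipticity ratio $K$} if $F(\cdot,0)=0$ and
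\[
\M^-(M-M')\le F(x,M)-F(x,M')\le\M^+(M-M').
\]

\begin{theorem}[Exact thresholds]\label{th:exact}
Let $n\in\{3,4\}$, $K_3:=4$ and $K_4:=3$. Consider the equation
\begin{equation}\label{eq:general}
\rho v-F(x,D^2v)=f,\qquad x\in\R^n.
\end{equation}
\begin{enumerate}[(i)]
\item If $K<K_n$, then \eqref{eq:general} has a unique bounded $L^p$-viscosity solution for every $F$ of ellipticity ratio $K$ and every bounded Borel $f$.
\item If $K>K_n$, there are $F$ of ellipticity ratio $K$ and $f\in C_c^\infty(\R^n)$ for which \eqref{eq:general} has two bounded $L^p$-viscosity solutions.
\end{enumerate}
\end{theorem}
\begin{proof}
Point (i) follows from Theorem \ref{th:cordes} and Remark \ref{rem:ratio}. We prove (ii).

For $n=4$ let $\xi_1,\dots,\xi_4$ be the standard basis. For $n=3$ let them be the vectors $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$ divided by $\sqrt3$. In both cases the matrices $Z_j:=\xi_j\otimes\xi_j$ are linearly independent, have trace one, and satisfy $\sum_jZ_j=\frac4nI$. Reversing one sign in this sum gives
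\[
Y_j:=\tfrac4nI-2Z_j.
\]
This matrix has the eigenvalue $4/n$ with multiplicity $n-1$, and the simple eigenvalue $4/n-2<0$. The ratio between the sum of its positive eigenvalues and the modulus of its negative eigenvalue is $2(n-1)/(n-2)=K_n$. Since $K>K_n$,
\begin{equation}\label{eq:Y}
\M^-(Y)<0<\M^+(Y)\qquad\text{for }Y=\pm Y_j,\quad j=1,\dots,4.
\end{equation}

Let $\eps>0$ be small. Define a martingale $c_t\in\R^4$ with $c_0=(1,1,1,1)$ by visiting the four coordinates cyclically. The visited coordinate is multiplied by $1+\eps$ with probability $2/(2+\eps)$, and by $-1$ with probability $\eps/(2+\eps)$. Let $\tau$ be the time of the first sign change, and stop the process at $\tau$. Set
\[
Q_t:=\sum_{j=1}^4c_{t,j}Z_j,\qquad R_t:=c_{t,1}Z_1+c_{t,2}Z_2-c_{t,3}Z_3-c_{t,4}Z_4,\qquad M_t^\pm:=R_t\mp\eps Q_t.
\]
Conditions (S1) and (S2) hold. At any time the four numbers $|c_{t,j}|$ agree up to a factor $1+\eps$. So in the rest of the proof we may normalize by their minimum.

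Before $\tau$, the matrices $M_t^\pm$ are within $O(\eps)$ of the non-zero traceless matrix $Z_1+Z_2-Z_3-Z_4$. This gives (S3), by Remark \ref{rem:S3}. At time $\tau$, the matrix $Q_\tau$ is within $O(\eps)$ of some $Y_j$. In $R_\tau$ exactly three of the four signs agree, so $M_\tau^\pm$ are within $O(\eps)$ of some $Y_j$ or $-Y_j$. By \eqref{eq:Y}, for small $\eps$ and every leaf $\omega$,
\begin{equation}\label{eq:three}
\M^+(M^+(\omega))>0,\qquad \M^-(M^-(\omega))<0,\qquad \M^-(M^-(\omega)-M^+(\omega))<0.
\end{equation}
For the last inequality we used $M_\tau^--M_\tau^+=2\eps Q_\tau$.

Apply Proposition \ref{prop:nonuniq} with $\A=\{I\le a\le KI\}$ and $N=0$. Define
\[
F(x,M):=\max\{\M^-(M),\ \M^-(M-M^+(\omega))\}\qquad\text{for }x\in O_\omega,
\]
and $F(x,M):=\tr M$ elsewhere. The first inequality in \eqref{eq:three} gives $F(x,0)=0$, so $F$ has ellipticity ratio $K$. On $O_\omega$ we have $F(x,M^+(\omega))\ge\M^-(0)=0$, and the other two inequalities give $F(x,M^-(\omega))<0$. Thus \eqref{eq:leaf} holds, and (ii) follows with $f=\rho\psi$.
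\end{proof}

\appendix
\section{Notations}\label{app:not}
The space of symmetric $n\times n$ matrices is $S^n$. For $a,M\in S^n$ we write $a:M=\tr(aM)$, $|M|=(M:M)^{1/2}$ and $M^\circ=M-\frac{\tr M}{n}I$. The standard basis of $\R^n$ is $e_1,\dots,e_n$, the open ball of radius $R$ about the origin is $B_R$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Lebesgue measure of a set $E$ is $|E|$. Sobolev derivatives are always taken with Borel representatives.

\section{$L^p$-viscosity solutions}\label{app:visc}
A continuous function $v$ is an \emph{$L^p$-viscosity subsolution} of \eqref{eq:HJB} if
\[
\operatorname*{ess\,liminf}_{x\to x_0}\big[\rho v(x)-H(x,D\varphi(x),D^2\varphi(x))\big]\le0
\]
whenever $\varphi\in W^{2,p}_{\rm loc}$ and $v-\varphi$ has a local maximum at $x_0$. Supersolutions are defined symmetrically, and a solution is both. We use the following known facts.
\begin{enumerate}[(B1)]
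\item Under Assumption \ref{hp:structure}, equation \eqref{eq:HJB} has an $L^p$-viscosity solution with $\rho\sup|v|\le\sup|H(\cdot,0,0)|$. This is the existence theorem of \cite{CKLS} on large balls, combined with the compactness and stability results quoted in (B2).
\item Let $H$ and $H_j$ satisfy Assumption \ref{hp:structure} with common bounds, and let $H_j=H$ for $x$ outside sets whose measures tend to $0$. Then every uniformly bounded sequence of $L^p$-viscosity solutions for $H_j$ has a subsequence converging locally uniformly to an $L^p$-viscosity solution for $H$. This follows from the Krylov-Safonov estimate and \cite[Theorem 3.8]{CCKS}.
\item Let $\A$ be a compact set of positive definite matrices, $N\ge0$, $\mu>0$, and let $g$ be bounded and Borel. There is a bounded $w\in W^{2,p}_{\rm loc}$ with
\[
\mu w-\mathcal P_\A(D^2w)-N|Dw|=g\quad\text{a.e.},
\]
whose $W^{2,p}$ norms on unit balls are uniformly bounded. Moreover, $w(x)$ is the supremum of $\E\int_0^\infty e^{-\mu t}g(y(t))dt$ over It\^o processes of class $(\A,N)$ starting at $x$. The leading coefficients here do not depend on $x$; see \cite[Theorem 3.1]{Sw} and \cite[Sections 3--5]{dF}.
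\end{enumerate}

\section{Krylov's estimates}\label{app:krylov}
An \emph{It\^o process of class $(\A,N)$} is a process $dy=b_t\,dt+\sqrt{2a_t}\,dW$ with progressively measurable $a_t\in\A$ and $|b_t|\le N$. Here $\A$ is a compact set of positive definite matrices. The following facts are from \cite[Chapter 2, Sections 3 and 6]{Kr}.
\begin{enumerate}[(C1)]
\item With $C=C(n,\A,N,\rho)$, for all Borel $f$ on $\R^n$ and $h$ on $\R^{n+1}$,
\[
\E\int_0^\infty e^{-\rho t}|f(y(t))|dt\le C\|f\|_{L^n},\qquad \E\int_0^\infty e^{-\rho t}|h(t,y(t))|dt\le C\|h\|_{L^{n+1}}.
\]
In particular $y(t)$ has a density for a.e.\ $t$.
\item If $a:\R^n\to\A$ and $b:\R^n\to\R^n$ are bounded and Borel, then $dy=b(y)dt+\sqrt{2a(y)}\,dW$ has a weak solution from every starting point.
\item Let $(a_j,b_j,l_j)$ and $(a,b,l)$ be uniformly bounded Borel functions, with $a_j,a\in\A$, which coincide outside sets whose measures tend to $0$. Let $y_j$ be weak solutions for $(a_j,b_j)$ starting at $0$. Then a subsequence converges in law to a weak solution $y$ for $(a,b)$, and along it
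\[
\E\int_0^\infty e^{-\rho t}l_j(y_j(t))dt\to\E\int_0^\infty e^{-\rho t}l(y(t))dt.
\]
This is the limiting argument behind (C2). The laws are tight, and (C1) allows one to replace Borel coefficients by continuous ones uniformly in $j$.
\end{enumerate}

\end{document}
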